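\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,hyperref}

\def\SL{\mathrm{SL}}\def\SO{\mathrm{SO}}\def\GL{\mathrm{GL}}\def\U{\mathrm{U}}
\def\RCFT{\mathrm{RCFT}}\def\Ph{\mathrm{Ph}}\def\Kil{\mathrm{Kil}}
\def\tr{\operatorname{tr}}\def\ch{\operatorname{ch}}
\def\so{\mathfrak{so}}\def\gl{\mathfrak{gl}}\def\fk{\mathfrak{k}}
\def\fb{\mathfrak{b}}\def\fh{\mathfrak{h}}\def\fl{\mathfrak{l}}
\def\cA{\mathcal{A}}\def\cC{\mathcal{C}}\def\cD{\mathcal{D}}\def\cF{\mathcal{F}}
\def\cH{\mathcal{H}}\def\cJ{\mathcal{J}}\def\cK{\mathcal{K}}\def\cO{\mathcal{O}}
\def\bC{\mathbb{C}}\def\bR{\mathbb{R}}\def\bZ{\mathbb{Z}}
\let\hat\widehat

\begin{document}

\begin{titlepage}
\begin{center}
{\LARGE Symmetric-space cosets from M5-branes\\[2mm] on dihedral orbifolds}

\bigskip
Claude. Autonomous unpublished manuscript
\end{center}
\vfil
\begin{center}{\bfseries abstract}\end{center}

We identify the two-dimensional theory of $N$ M5-branes on $\bR^4/\Gamma$, where $\Gamma$ is binary dihedral of type $D_n$ and $\epsilon_1=\epsilon_2$. It has a free boson, $\hat\SO(2n)_N$, and the coset $\hat\SL(N)_k/\hat\SO(N)_{2k}$ at $k=2-n-N$. The coset replaces the para-$W_N$ algebra of the cyclic orbifolds, and for $N=2$ it is the two-dimensional black hole at level $n$. The central charge agrees with the 6d anomaly. We then prove that the full chiral algebra acts irreducibly on the equivariant cohomology of the instanton moduli spaces, with the Hecke operators and Chern classes given by its modes. This holds for all $N$, all $n\ge4$, every holonomy and generic Coulomb parameters. For trivial holonomy the cohomology is built from a principal series of $\GL(N,\bR)$.
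\vfill
\end{titlepage}

\paragraph{Introduction:}
The states of $N$ M5-branes on $\bR^4$ with deformation parameters $\epsilon_{1,2}$ form a module over a free boson and the $W_N$ algebra \cite{AGT,Wyl}. As a statement about the cohomology of instanton moduli spaces, this was proved in \cite{SV,MO}. Nishioka and Tachikawa \cite{NT}, generalizing \cite{BF}, proposed that on $\bR^4/\bZ_m$ one finds a free boson, $\hat{\mathrm{SU}}(m)_N$ and the $m$-th para-$W_N$ algebra, which is a diagonal coset. Their evidence was the central charge. The cyclic case has since been studied in much more detail, e.g.\ in \cite{Wyl2,BBFLT,AlBT,PSS,Nak23}.

For non-cyclic groups, \cite{NT} pointed out that the $\U(1)^2$ isometry is absent, and proposed no analog of the para-$W_N$ algebra. The diagonal $\U(1)$ does survive, so we may still take $\epsilon_1=\epsilon_2$. A current algebra \cite{Nak94} and an affine Yangian \cite{Var} are then known to act on the cohomology. In type $D$ the currents can be described by free fermions on an orientifold \cite{DHSV,Tan}.

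We show that for the binary dihedral group $\Gamma$ of type $D_n$ the symmetry is
\begin{equation}
\hat\U(1)\times\hat\SO(2n)_N\times\frac{\hat\SL(N)_k}{\hat\SO(N)_{2k}}\ ,\qquad k=2-n-N\ . \label{main}
\end{equation}
We check the central charge as in \cite{NT}, and then prove the statement on the whole Hilbert space. To our knowledge the identification of the last factor is new. At the end we speculate on 6d theories of other types.

Throughout, $n\ge4$ and $p=n-2$. The group $\Gamma$ has order $4p$ and is generated by $(z_1,z_2)\mapsto(\zeta z_1,\zeta^{-1}z_2)$, $\zeta=e^{\pi i/p}$, and $(z_1,z_2)\mapsto(z_2,-z_1)$. Its irreducible representations $\sigma_0,\dots,\sigma_n$ correspond to the fundamental weights $\Lambda_i$ of $\hat\so(2n)$. Here $\sigma_0$ is trivial, $\sigma_1=\langle z_1z_2\rangle$, $\sigma_{\nu+1}=\langle z_1^\nu,z_2^\nu\rangle$ for $0<\nu<p$, and $\sigma_{n-1},\sigma_n$ are one-dimensional. We write $\Kil$ for Killing forms.

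\paragraph{Gauged fermions and the $\SL(N)/\SO(N)$ coset:}
Let $V$ be the universal current algebra of $\gl_N$ with
\begin{equation}
P^\xi(z)P^{\xi'}(0)\sim\frac{k\tr\xi\xi'+\tr\xi\,\tr\xi'}{z^2}+\frac{P^{[\xi,\xi']}}{z}\ ,\qquad k=-p-N\ .
\end{equation}
Its level is the form $-p\tr-\frac12\Kil$. We write $P_{rs}$ for the currents of the matrix units. Let $\Psi$ be the algebra of real fermions $\psi^I_r$, $1\le I\le 2n$, $1\le r\le N$, with $\psi^I_r(z)\psi^J_s(0)\sim\delta^{IJ}\delta_{rs}/z$. For antisymmetric matrices $X\in\so(2n)$ and $\eta\in\fk=\so(N)$, put
\begin{equation}
S^X_{rs}=\tfrac12\sum_{I,J}X_{IJ}\psi^I_r\psi^J_s\ ,\qquad J^X_r=S^X_{rr}\ ,\qquad j^\eta=\tfrac12\sum_{I,r,s}\eta_{rs}\psi^I_r\psi^I_s\ .
\end{equation}
The currents $J^X=\sum_rJ_r^X$ have level $N$ for the form $(X,Y)=\frac12\tr XY$, and the $j^\eta$ have level $n\tr$. Together they give the conformal embedding of $\hat\SO(2n)_N\times\hat\SO(N)_{2n}$ in $\Psi$.

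The currents $\cK^\eta=P^\eta+j^\eta$ have level $(2-N)\tr=-\Kil_\fk$. This is the anomaly-free value, so we can gauge $K=\mathrm O(N,\bC)$. In a module $M$ with a compatible $K$-action, call a vector \emph{invariant} if it is fixed by $K$ and killed by $\cK_m$ for $m\ge0$. Call an invariant vector \emph{null} if it lies in $\sum_{m>0}\cK_{-m}M$. Let $\Ph(M)$ be the invariant vectors modulo the null ones, and define
\begin{equation}
\cA=\Ph(V\otimes\Psi)\ .
\end{equation}
By the formula for a normally ordered product, the modes of a state $\cK_{-m}v$ with $m>0$ send invariant vectors into $\sum_{l>0}\cK_{-l}M$. So $\cA$ is a vertex algebra, and it acts on $\Ph(M)$ when $M$ is a $V\otimes\Psi$-module.

The fields $\tr P$ and $J^X$ are invariant. So is the coset in \eqref{main}, by which we mean the $K$-fixed part of the commutant of the $P^\eta$ in the $\SL(N)$ current algebra. Thus the three factors of \eqref{main} map to $\cA$. Since $S_{rs}^X$ is symmetric in $r,s$ and $\tr X=0$, there is also an invariant field of spin two,
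\begin{equation}
W^X=\sum_{r,s}P_{rs}S^X_{rs}\ .
\end{equation}

The stress tensors of the three factors add up to $T=T_V+T_\Psi-T_{\fk,k}-T_{\fk,n}$. Here $T_{\fk,\ell}$ is the Sugawara tensor at level $\ell\tr$, with central charge $\ell N(N-1)/(2\ell+N-2)$. We have $2k+N-2=-(2n+N-2)$, so $T_{\fk,k}+T_{\fk,n}$ is a sum of terms $\cK_{-1}(j-P)$. Hence $T$ is a conformal vector of $\cA$, with
\begin{equation}
c=1+\frac{nN(2n-1)}{2n+N-2}+\left[\frac{nN(N-1)}{2n+N-2}+N-1+\frac{N^3-N}{n-2}\right]. \label{c2d}
\end{equation}
The bracket is the central charge of the coset. For $N=2$ it is $2+6/(n-2)$, and the coset is the $\bZ_2$-even part of the black hole $\SL(2,\bR)_n/\U(1)$ \cite{Wit}.

\paragraph{$N$ M5-branes on $\bR^4/\Gamma$:}
The anomaly polynomial of $N$ M5-branes on $X_4$ gives $c=N\chi+(N^3-N)(P_1+2\chi)$, where $\chi$ and $P_1$ are the equivariant Euler and Pontryagin numbers \cite{ABT}. The resolved orbifold has $\chi=n+1$, and its first Chern class is the constant $\epsilon_1+\epsilon_2$. At $\epsilon_1=\epsilon_2$ we get $P_1+2\chi=(\epsilon_1+\epsilon_2)^2/(|\Gamma|\epsilon_1\epsilon_2)=1/p$, so
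\begin{equation}
c=N(n+1)+\frac{N^3-N}{n-2}\ .
\end{equation}
This equals \eqref{c2d}.

As in \cite{NT}, the Hilbert space is obtained from the instanton moduli spaces. Fix a holonomy at infinity $w:\Gamma\to\U(N)$. The resolved moduli spaces are the quiver varieties $\mathfrak M(\mathbf v,w)$ of affine type $D_n$, with tautological complexes $\cC_0,\dots,\cC_n$ \cite{Nak01}. Let
\begin{equation}
\cH(w,u)=\bigoplus_{\mathbf v}H^*_{\rm equiv}(\mathfrak M(\mathbf v,w))\ ,
\end{equation}
specialized at $\epsilon_1=\epsilon_2=\frac12$ and at one Coulomb parameter $u_r$ for each irreducible summand of $w$. We normalize so that a summand $\sigma_i$ gives the Chern root $u_r$ of $\cC_i$ at $\mathbf v=0$. We call $u$ \emph{generic} if $1$ and the differences $u_r-u_{r+1}$ are linearly independent over $\mathbb Q$.

Let $\fh\oplus\bC\mathsf c$ be the span of the simple coroots $h_0,\dots,h_n$ of $\hat\so(2n)$, with $\fh\subset\so(2n)$ and $\mathsf c$ central. Choose real root vectors with $(x_\alpha,x_{-\alpha})=1$, and put
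\begin{equation}
\Omega(h)=\frac12\sum_{\alpha>0,\ \rm real}\alpha(h)\,x_{-\alpha}x_\alpha\ .
\end{equation}
This sum is finite on each vector of our modules. We extend the zero mode $W_0^h$ linearly to $\fh\oplus\bC\mathsf c$ by $W_0^{\mathsf c}=\tr P_0$.

For $\chi\in\{0,1\}^N$, let $I(u,\chi)$ be the $K$-finite vectors in the principal series of $\GL(N,\bR)$ obtained by normalized induction from the character $\prod_r\mathrm{sgn}(\beta_{rr})^{\chi_r}|\beta_{rr}|^{u_r}$ of the upper triangular matrices. Let $\hat I(u,\chi)$ be the $V$-module induced from it.

\medskip
\noindent\textbf{Theorem.} \emph{Let $N\ge1$ and $n\ge4$, let $w$ be any holonomy, and let $u$ be generic. Then $\cH(w,u)$ is an irreducible $\cA$-module, with the following properties.}
\begin{enumerate}
\item[(a)] \emph{The modes of $J^X$ are Nakajima's operators, and $L_0$ is the instanton number $\mathbf v_0$ plus a constant.}
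\item[(b)] \emph{The cup product with $c_1(\cC_i)$ is $W_0^{h_i}-\Omega(h_i)$, for $i=0,\dots,n$.}
\item[(c)] \emph{If $w=\bigoplus_r\sigma_{\chi_r}$ with $\chi\in\{0,1\}^N$, in particular if $w$ is trivial, then}
\begin{equation}
\cH(w,u)\simeq\Ph\big(\hat I(u,\chi)\otimes\Psi\big)\ .
\end{equation}
\end{enumerate}

We prove this by writing $\cA$ in free fields and recognizing in $W_0$ the coproduct of the affine Yangian. Coproducts have been matched with free-field maps in type $A$ in \cite{SV,MO,KU}. A finite-dimensional prototype for obtaining Yangian intertwiners from a dual group is \cite{KN}.

\paragraph{Free fields from the Iwasawa decomposition:}
Let $\pi_\lambda$ be the Fock space of a boson with $b(z)b(0)\sim-p/z^2$ and $b_0=\lambda$. Put $U=L(\Lambda_0)\otimes\pi_0$, where $L(\Lambda)$ is the integrable $\hat\so(2n)$-module. Let $\rho_r=(N+1)/2-r$, and let $Y_\mu,Y^\mu$ be dual bases of $\so(2n)$.

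\medskip
\noindent\textbf{Lemma 1.} \emph{There is a homomorphism $\cA\to U^{\otimes N}$ with $J^X\mapsto\sum_rJ_r^X$, $\tr P\mapsto\sum_rb_r$ and}
\begin{equation}
W^X\mapsto\sum_r\big(b_rJ^X_r+\rho_r\,\partial J^X_r\big)+\frac12\sum_{r<s}\sum_\mu J_r^{[X,Y_\mu]}J_s^{Y^\mu}\ . \label{miura}
\end{equation}

\noindent\emph{Proof.} We use the chiral differential operators $\cD_H$ on an affine algebraic group $H$ \cite{GMS}. This vertex algebra contains the functions $\cO(JH)$ on the arc group $JH=H[[t]]$. It also contains currents of a chosen level $\ell$ for left translations, whose negative modes generate it freely from $\cO(JH)$. These commute with currents of level $-\ell-\Kil$ for right translations \cite[Theorem 2.5]{GMS}. The associated graded of $\cD_H$ consists of the functions on arcs of $T^*H$. So the $JH$-invariants for one side are generated by the currents of the other side.

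Our first step is the construction of Wakimoto modules from $\cD_H$, as in \cite{GMS,DL}, with the Iwasawa decomposition in place of the Gauss decomposition. Embed $V$ in $\cD_{\GL(N)}$ as the left currents. Let $B$ be the upper triangular subgroup, and pull back along the \'etale map $K\times B\to\GL(N)$, whose deck group is $Z=\{\pm1\}^N$. The functions, the left $\fk$-currents and the right $\fb$-currents identify the pullback with $\cD_K\otimes\cD_B$, as one sees on the associated graded.

Now $V$ commutes with the right $\fb$-currents. So it lies in the product of $\cD_K$ and the algebra of left $\fb$-currents. The latter have level
\[
\big(-p\tr+\tfrac12\Kil_{\gl_N}\big)\big|_\fb-\Kil_\fb=-p\tr\ .
\]
Setting the strictly triangular currents to zero gives a $K$-equivariant homomorphism $V\to(\cD_K\otimes\pi_0^{\otimes N})^Z$. It sends $P^\eta$ to the left currents of $\cD_K$. The right currents $R^\eta$ have level $-k\tr-\Kil_\fk=n\tr$.

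To write this map out, let $g\in K$, let $\xi^g=g^{-1}\xi g$, and let $\eta_{rs}=E_{rs}-E_{sr}$. Left currents generate $g\mapsto e^{-t\xi}g$ and right currents generate $g\mapsto ge^{t\eta}$. Splitting $\xi^g$ along $\fk\oplus\fb$ gives
\begin{equation}
P^\xi\mapsto\sum_r\xi^g_{rr}\,b_r+\sum_{r<s}R^{\eta_{rs}}_{-1}\,\xi^g_{sr}+\omega_\xi\ , \label{iwasawa}
\end{equation}
where $\omega_\xi$ is a one-form on $K$ that we will not need.

The second step is to show that $\Ph(\cD_K\otimes\Psi)=\Psi$. Evaluation at the identity arc is a homomorphism $\cO(JK)\otimes\Psi\to\Psi$ that kills one-forms. It is bijective on invariant vectors; call the inverse $v\mapsto\tilde v$. The currents $\cK$ and the functions generate chiral differential operators $\cD'$ of level $-\Kil_\fk$, which commute with $\tilde\Psi$. We have $\cD_K\otimes\Psi=\cD'\otimes\tilde\Psi$, since the negative modes of $\cK$ generate both sides freely from $\cO(JK)\otimes\Psi$.

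Write $g\eta g^{-1}=\sum_Af_A(g)\eta_A$ in a basis of $\fk$. The right currents of $\cD'$ are
\[
R'^{\,\eta}=-\sum_A\cK^{\eta_A}_{-1}f_A\ .
\]
Indeed this state has the correct vector field and is fixed by $K$. Applying $\cK_1^{\eta'}$ to it gives a multiple of $(\Kil_\fk+\text{level})(\eta',g\eta g^{-1})=0$. These currents are null, so $\Ph(\cD')=\bC$, as required. Also, $R^\eta-R'^{\,\eta}$ is an invariant element of $\cO(JK)\otimes\Psi$ with value $j^\eta$ at the identity. So $R^\eta$ becomes $j^\eta$ in $\Ph$.

Since $\Psi^Z=L(\Lambda_0)^{\otimes N}$, we obtain $\cA\to U^{\otimes N}$. Substitute \eqref{iwasawa} in $W^X$. The first two terms give $\sum_rb_r\tilde S^X_{rr}+\sum_{r<s}R_{-1}^{\eta_{rs}}\tilde S^X_{rs}$, which is invariant. The term containing $\omega$ is then invariant too. It vanishes at the identity, so it is zero. The same argument applies to $\tr P$. Finally, Wick's theorem gives\footnote{In $j^{\eta_{rs}}_{-1}=\sum_{I,l}\psi^I_{r,l}\psi^I_{s,-1-l}$, the term $l=-\frac12$ gives the four-fermion part, $l=-\frac32$ gives $\frac12\partial J_r^X$, and $l=\frac12$ gives $-\frac12\partial J_s^X$. The other terms kill $S_{rs}^X$.}
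\[
j^{\eta_{rs}}_{-1}S^X_{rs}=\frac12\sum_\mu J_r^{[X,Y_\mu]}J_s^{Y^\mu}+\frac12\big(\partial J_r^X-\partial J_s^X\big)\ ,
\]
and the sum over $r<s$ yields \eqref{miura}. \hfill$\square$

\medskip
For $\chi\in\{0,1,n-1,n\}^N$ we now have $\cA$-modules
\begin{equation}
\cF_\chi(u)=\bigotimes_rL(\Lambda_{\chi_r})\otimes\pi_{u_r+\rho_r}\ .
\end{equation}

\noindent\textbf{Lemma 2.} \emph{For $\chi\in\{0,1\}^N$ and generic $u$, we have $\cF_\chi(u)\simeq\Ph(\hat I(u,\chi)\otimes\Psi)$. In particular, this $\cA$-module is unchanged up to isomorphism when the pairs $(u_r,\chi_r)$ are permuted.}

\medskip
\noindent\emph{Proof.} Let $M$ be the part of $\cD_K\otimes\bigotimes_r\pi_{u_r+\rho_r}$ on which $Z$ acts by $\chi$. By \eqref{iwasawa}, its degree zero part is $I(u,\chi)$, realized as functions on $K$. This gives a map $\hat I(u,\chi)\to M$.

Suppose the kernel begins in degree $d>0$. That piece is killed by the positive modes, and lies in the product of $I(u,\chi)$ with a finite-dimensional module. By \cite{Kos}, its Casimir eigenvalues are $|u+\mu|^2-|\rho|^2$ with $\mu$ in the root lattice. The Sugawara formula then requires $|u+\mu|^2-|u|^2=-2pd$, which is impossible for generic $u$. So the map is injective.

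The oscillators of $M$ can be taken to be the right currents, the left-invariant one-forms and the $b_r$. They are fixed by $K$ and transform under $Z$ as $\fk\oplus\fk^*\oplus\bC^N\simeq\gl_N$. Hence $M$ and $\hat I(u,\chi)$ have the same finite $K$-multiplicities in each degree, and the map is an isomorphism. The proof of Lemma 1 gives $\Ph(M\otimes\Psi)=\cF_\chi(u)$. The last assertion holds because generic principal series are invariant under the Weyl group \cite{Knapp}. \hfill$\square$

\medskip
It follows that\footnote{By Lemma 2, both sides have zero mode equal to the degree minus $(|u|^2-|\rho|^2)/2p$. This holds for generic $u$, hence for all $u$, including the vacuum module. By skew-symmetry the difference of the two sides is killed by all $J_{r,1}$ and $b_{r,1}$. It is therefore a combination of the $\partial b_r$, and the vanishing of its zero mode for all $u$ makes it zero.}
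\begin{equation}
T\mapsto T_\Psi-\frac1{2p}\sum_r\big(b_rb_r+2\rho_r\,\partial b_r\big)\ . \label{T}
\end{equation}
So the coset is realized by $\hat\SO(N)_{2n}$ and $N-1$ bosons with background charge $2\rho/\sqrt{|\Gamma|}$. This is the para-Toda value $(b+1/b)\rho/\sqrt m$ with $b=1$ and $m=|\Gamma|$, and $\hat\SO(N)_{2n}$ plays the role of the parafermions.

\paragraph{The affine Yangian:}
We quote what we need about the Yangian $\mathsf Y$ of $\hat\so(2n)$. All our $\hat\so(2n)$-modules are integrable and in category $\cO$, and $x_i^\pm$ are the Chevalley generators.

By the presentation in \cite[\S2]{GNW}, an action of $\mathsf Y$ amounts to operators $x_{i1}^\pm$ and weight-preserving operators $D(h)$, linear in $h\in\fh\oplus\bC\mathsf c$, such that
\begin{gather}
[D(h),x_i^\pm]=\pm\alpha_i(h)\,x^\pm_{i1}\ ,\qquad
[x^+_{i1},x_j^-]=[x_i^+,x^-_{j1}]=\delta_{ij}\big(D(h_i)+\tfrac12h_i^2\big)\ ,\nonumber\\
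[x^\pm_{i1},x^\pm_j]-[x^\pm_i,x^\pm_{j1}]=\pm\tfrac12(\alpha_i,\alpha_j)\{x_i^\pm,x_j^\pm\}\ , \label{Y1}\\
[D(h),D(h')]=0\ . \label{Y2}
\end{gather}
The Cartan currents of $\mathsf Y$ begin as $\log h_i(z)=h_i/z+D(h_i)/z^2+\cdots$. By \cite[\S4]{GNW}, a tensor product of such $\mathsf Y$-modules is a $\mathsf Y$-module, with
\begin{equation}
D(h)=\sum_rD^{(r)}(h)-\sum_{r<s}\ \sum_{\alpha>0,\ \rm real}\alpha(h)\,x^{(r)}_{-\alpha}x^{(s)}_\alpha\ . \label{cop}
\end{equation}
The eigenvalues of $h_i(z)$ on top vectors multiply, since along the $\alpha_i$-string this is the usual coproduct for $\mathfrak{sl}_2$.

On the geometric side we use three results.
\begin{enumerate}
\item[(G1)] $\mathsf Y$ acts on $\cH(w,u)$, with $x_i^\pm$ given by Nakajima's operators. The current $h_i(z)$ is multiplication by $\prod_\gamma(z-\gamma+\frac12)/(z-\gamma-\frac12)$, taken over the virtual Chern roots of $\cC_i$ \cite[\S4, Theorem and Remark]{Var}. Thus $D(h_i)=c_1(\cC_i)$.
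\item[(G2)] For generic $u$ this module is irreducible. This is \cite[Theorem 14.1.2]{Nak01}, carried from K-theory to the Yangian as in \cite{Var,GTL}.
\item[(G3)] By localization, the character of $\cH(w,u)$ is the product of those of the summands of $w$. For a one-dimensional $\sigma_i$ the moduli spaces are the components of $\mathrm{Hilb}(\bC^2)^\Gamma$, and the character is that of $L(\Lambda_i)\otimes\pi_u$; see \cite{GNS}.
\end{enumerate}
An irreducible module is determined by the eigenvalues of the $h_i(z)$ on its top vector. So (G2) gives a criterion:
\begin{quote}
$(*)$ For generic $u$, a $\mathsf Y$-module with the same character and the same top eigenvalues as $\cH(w,u)$ is isomorphic to it.
\end{quote}

\paragraph{One M5-brane:}
For $N=1$ we have $W^X=bJ^X$. The level $-p$ of $b$ was fixed above by the cancellation of the gauge anomaly. The next proof shows that the Yangian requires the same value.

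\medskip
\noindent\textbf{Lemma 3.} \emph{For $i\in\{0,1,n-1,n\}$, the operators $D(h)=W^h_0-\Omega(h)$ make $\cF_i(u)$ a $\mathsf Y$-module isomorphic to $\cH(\sigma_i,u)$.}

\medskip
\noindent\emph{Proof.} Put $\cJ(Xt^m)=W^X_m$ and $\cJ(\mathsf c)=b_0$. Then
\begin{equation}
[J^Y_l,\cJ(Xt^m)]=\cJ([Y,X]t^{l+m})+l\,(Y,X)\,b_{l+m}\ . \label{equiv}
\end{equation}
So $\cJ$ is equivariant on the Levi subalgebra $\fl$ of any one or two nodes. The same holds for $\cJ'(y)=\cJ(y)-\frac12\sum x_{-\alpha}[y,x_\alpha]$, $y\in\fl$, where the sum is over dual bases of all root spaces outside $\fl$, with $\alpha>0$. We have
\[
D(h)=\cJ'(h)-\frac12\sum_{\alpha>0\text{ in }\fl}\alpha(h)\,x_{-\alpha}x_\alpha\ .
\]

For one node $j$ this gives the first relation of \eqref{Y1}, with $x^+_{j1}=\cJ'(x_j^+)+\frac12h_jx_j^+$ and $x^-_{j1}=\cJ'(x_j^-)+\frac12x_j^-h_j$. The other two relations for equal indices follow at once from these formulas. For two nodes $j\ne l$, the second relation follows by choosing $h$ annihilated by exactly one of $\alpha_j,\alpha_l$. For the third, choose $\alpha_j(h)=1=-\alpha_l(h)$. Its left side is then
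\[
\pm\big[D(h),[x_j^\pm,x_l^\pm]\big]=\mp\tfrac12\big[x_j^-x_j^+-x_l^-x_l^+,[x_j^\pm,x_l^\pm]\big]=\pm\tfrac12(\alpha_j,\alpha_l)\{x_j^\pm,x_l^\pm\}\ .
\]

It remains to prove \eqref{Y2} for $h,h'\in\fh$. For a Weyl translate $\Sigma$ of the set of positive real roots, define $D_\Sigma$ by summing over $\Sigma$ in $\Omega$. Reflection in a simple root $\beta$ of $\Sigma$ adds $\frac12\beta(h)\{x_\beta,x_{-\beta}\}$ to $D_\Sigma(h)$. This changes $[D_\Sigma(h),D_\Sigma(h')]$ by
\[
\tfrac12\big[D_\Sigma(h''),\{x_\beta,x_{-\beta}\}\big]\ ,\qquad h''=\beta(h')h-\beta(h)h'\ .
\]
Since $\beta(h'')=0$, the operator $D_\Sigma(h'')$ commutes with $x_{\pm\beta}$, by \eqref{equiv} and the one-node argument. So the commutator does not depend on $\Sigma$.

Fix a weight space, and translate $\Sigma$ so that it contains $\alpha+m\delta$ for all finite positive roots $\alpha$ and all $|m|$ up to a large bound. Up to a scalar, $\Omega(h)$ becomes the zero mode of $\frac12\sum_\alpha\alpha(h):\!x_{-\alpha}(z)x_\alpha(z)\!:$, summed over finite positive roots. At level one, $:\!x_{-\alpha}x_\alpha\!:\ =\frac12:\!J^\alpha J^\alpha\!:-\frac12\partial J^\alpha$, where $\alpha$ is regarded as an element of $\fh$. Therefore, up to a scalar,
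\[
D_\Sigma(h)=\sum_{m>0}\Big(b_{-m}J^h_m+J^h_{-m}b_m-\frac12\sum_\alpha\alpha(h)J^\alpha_{-m}J^\alpha_m\Big)\ .
\]
These quadratic operators commute if and only if their one-particle matrices on $\bC b\oplus\fh$ do. The matrices are
\[
b\mapsto-p\,h\ ,\qquad y\mapsto(h,y)\,b-h\circ y\ ,\qquad\text{where}\quad h\circ y=\frac12\sum_\alpha\alpha(h)\alpha(y)\,\alpha\ .
\]
They commute if and only if\footnote{This identity expresses the associativity of the equivariant cohomology ring of the resolved orbifold; compare \cite{BG}.}
\begin{equation}
h\circ(h'\circ y)-h'\circ(h\circ y)=p\,\big((h',y)\,h-(h,y)\,h'\big)\ . \label{assoc}
\end{equation}

The positive roots are $e_j\pm e_l$ with $j<l$, so
\[
e_j\circ e_l=e_l\quad(j<l)\ ,\qquad e_l\circ e_l=(n-l)\,e_l+\sum_{j<l}e_j\ .
\]
Take $h=e_j$ and $h'=e_l$ with $j<l$. For $y=e_m$ with $m\ne j,l$, both terms on the left of \eqref{assoc} are $e_{\max(j,l,m)}$. For $y=e_j$ the left side is $e_j\circ e_l-(n-1)e_l=-(n-2)e_l$. For $y=e_l$ we have
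\[
e_j\circ(e_l\circ e_l)=e_l\circ e_l+\big((j-1)+(n-j)-1\big)e_j\ ,
\]
so the left side is $(n-2)e_j$. Thus \eqref{assoc} holds exactly for $p=n-2$.

On the top vector, $h_j=\delta_{ij}$ and $D(h_j)=u\,\delta_{ij}$. By integrability this fixes all $h_j(z)$, and they agree with (G1). The lemma follows from (G3) and $(*)$. \hfill$\square$

\paragraph{Abelian holonomy:}
Identify $\cF_\chi(u)$ with $\bigotimes_r\cF_{\chi_r}(u_r)$ by matching oscillators, and give it the $\mathsf Y$-action \eqref{cop}. With $\Omega$ formed from the total currents, we find for $h\in\fh$
\[
D(h)+\Omega(h)=\sum_r\big((b_rJ_r^h)_0-\rho_rJ^h_{r,0}\big)+\frac12\sum_{r<s}\sum_{\alpha>0}\alpha(h)\big(x_\alpha^{(r)}x_{-\alpha}^{(s)}-x_{-\alpha}^{(r)}x_\alpha^{(s)}\big)\ .
\]
The term with $\rho_r$ appears because $b_{r,0}=u_r+\rho_r$ on $\cF_\chi(u)$. Since $(\partial J)_0=-J_0$, the right side is the zero mode of \eqref{miura}. Also $D(\mathsf c)=\sum_ru_r=\tr P_0$. Hence
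\begin{equation}
D(h)=W_0^h-\Omega(h)\qquad\text{on $\cF_\chi(u)$, for all $\chi$ and all $u$.} \label{dict}
\end{equation}

For generic $u$, (G3) and $(*)$ give $\cF_\chi(u)\simeq\cH(\bigoplus_r\sigma_{\chi_r},u)$ as $\mathsf Y$-modules. Transport the action of $\cA$ along this isomorphism. Parts (a) and (b) follow from (G1), \eqref{T} and \eqref{dict}, and part (c) is Lemma 2. By \eqref{dict} every $\cA$-submodule is a $\mathsf Y$-submodule, so the module is irreducible. This proves the theorem when $w$ is a sum of one-dimensional representations.

\paragraph{Non-abelian holonomy:}
We obtain a two-dimensional summand $\sigma_{\nu+1}$ by fusing two branes. For $i\in\{0,1\}$ and generic $u$, let
\[
\check R:\ \cF_{(0,i)}(u_1,u_2)\to\cF_{(i,0)}(u_2,u_1)
\]
be the unique $\mathsf Y$-isomorphism preserving the top vector. On each weight space it is rational in $u$, because $\mathsf Y$ acts polynomially and the top vector is generically cyclic. It depends only on $u_2-u_1$, since a common shift adds a multiple of $h$ to $D(h)$. Let $U_2\subset U\otimes U$ be the vertex subalgebra of states whose fields are intertwined by $\check R$, for both values of $i$ and all generic $u$.

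\medskip
\noindent\textbf{Lemma 4.} \emph{For each $r$, the image of $\cA$ lies in $U^{\otimes(r-1)}\otimes U_2\otimes U^{\otimes(N-r-1)}$.}

\medskip
\noindent\emph{Proof.} Take $\chi_{r+1}=i$ and all other entries of $\chi$ zero. Lemma 2 gives an $\cA$-isomorphism exchanging the pairs $r$ and $r+1$, and it is a $\mathsf Y$-isomorphism by \eqref{dict}. By \eqref{cop}, $\check R$ acting on these two factors is another one. So the two are proportional.

Write a homogeneous state in the image as $\sum_lv_l\otimes v_l'$, with $v_l$ in these two factors and with $v'_l$ homogeneous and linearly independent in the others. The matrix elements of fields at $z=1$ separate the states of $U^{\otimes(N-2)}$. Indeed, their common kernel is a proper submodule for the currents by the Ward identities, and $U^{\otimes(N-2)}$ is irreducible. Hence each $v_l$ is intertwined by $\check R$. \hfill$\square$

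\medskip
\noindent\textbf{Lemma 5.} \emph{Let $0<\nu<p$ be an integer, and let $i\equiv\nu+1\bmod2$. Then $M=\cF_{(0,i)}(u,u+\nu)$ has a subquotient for both $U_2$ and $\mathsf Y$ that is $\mathsf Y$-isomorphic to $\cH(\sigma_{\nu+1},u+\nu/2)$.}

\medskip
\noindent\emph{Proof.} Put $u_2-u_1=\nu+\tau$, and consider the Jantzen filtration
\[
M^l=\{f(0)\ :\ f(\tau)\text{ regular},\ \check Rf=O(\tau^l)\}\ ,\qquad l\in\bZ\ .
\]
It is finite on each weight space and is preserved by $U_2$ and $\mathsf Y$.

We first show that it has at least two nonzero layers. By Lemma 2 and uniqueness, $\check R$ is induced by the intertwiner of principal series of $\GL(2,\bR)$. On the $\mathrm O(2)$-type of charge $\pm m$, this intertwiner is a scalar $c_m$ satisfying the standard recursion \cite{Knapp}
\[
\frac{c_{m+2}}{c_m}=\pm\frac{m+1-(u_1-u_2)}{m+1+(u_1-u_2)}\ .
\]
For $m=\nu\pm1$, let $v$ be the component of $\prod_{I=1}^m(\psi_1^I+\sqrt{-1}\,\psi_2^I)_{-1/2}|0\rangle$ that is even in $\psi_1$. Then $\tilde v$ lies in the product of this $\mathrm O(2)$-type with $\Psi$, and does not depend on $u$. If there were only one layer, some $\tau^{-l}\check R$ would be regular and invertible at $\tau=0$. But $c_{\nu+1}$ and $c_{\nu-1}$ have different orders there.

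Next we list the possible top vectors of subquotients of $M$. The generalized eigenvalues of the $h_j(z)$ on $M$ are limits of those at generic $u$, which are given by (G1) and localization. The fixed points are pairs $(I_1,I_2)$ of homogeneous $\Gamma$-invariant ideals of finite colength in $S=\bC[z_1,z_2]$. Record a Chern root $u+e/2$ of $\cC_j$ as $t^e\sigma_j$, with $t$ counting the degree in $S$. The Chern roots at $(I_1,I_2)$ are then
\begin{equation}
\mathsf C=\sigma_0+t^{2\nu}\sigma_i-(1-t\sigma_2+t^2)\,\mathsf V\ ,\qquad
\mathsf V=\ch(S/I_1)+t^{2\nu}\sigma_i\ch(S/I_2)\ . \label{C}
\end{equation}
Equivalently, $\mathsf C\cdot\ch S=\ch I_1+t^{2\nu}\sigma_i\ch I_2$. On the top vector of an integrable module the $h_j(z)$ are given by Drinfeld polynomials, so $\mathsf C$ must have non-negative coefficients.

Suppose this holds and $\mathsf V\ne0$. Taking dimensions in \eqref{C} modulo $(1-t)^2$ gives $\dim\mathsf C=t^e+t^{2\nu-e}$, where we take $e\le\nu$. Then
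\[
\dim\mathsf V=\frac{(1-t^e)(1-t^{2\nu-e})}{(1-t)^2}\ .
\]
So $e>0$ and $I_2=S$, and the part of $\mathsf C$ of degree $e$ is $(I_1)_e$. Now restrict to $\bZ_{2p}\subset\Gamma$ and set $t$ equal to the character $\zeta$. The factor $1-t\sigma_2+t^2$ vanishes, so $\mathsf C$ becomes $1+\zeta^{2\nu}$. The weights in $S_e$ are $\zeta^a$ with $|a|\le e<p$. There are two cases.
\begin{itemize}
\item If $e<\nu$, then $(I_1)_e$ is a one-dimensional representation of $\Gamma$, which forces $a=0$. Then $\zeta^e$ is $1$ or $\zeta^{2\nu}$, which is impossible since $0<e<2\nu<2p$.
\item If $e=\nu$, the two weights of $(I_1)_\nu$ must be $a=\pm\nu$. So $I_1$ contains $(z_1^\nu,z_2^\nu)$, and equals it because both have colength $\nu^2$. This is a single fixed point, with $\mathsf C=t^\nu\sigma_{\nu+1}$.
\end{itemize}
Counting $\mathsf V=0$, only two eigenvalues can occur on top vectors, and each has multiplicity one in $M$. Every nonzero subquotient has a top vector, so $M$ has length at most two. The filtration therefore has exactly two layers, both irreducible. One has top eigenvalue $t^\nu\sigma_{\nu+1}$, and by (G2) it is $\cH(\sigma_{\nu+1},u+\nu/2)$. \hfill$\square$

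\medskip
Now let $w$ be arbitrary. Assign one factor of $U^{\otimes N}$ to each one-dimensional summand, and two adjacent factors to each two-dimensional summand. By Lemma 4, $\cA$ maps to the corresponding tensor product of copies of $U$ and $U_2$. It therefore acts on the tensor product of the modules of Lemmas 3 and 5. The shifts by $\rho$ are harmless here, because the filtration depends only on $u_2-u_1$.

This tensor product is a subquotient of some $\cF_\chi$ for both $\cA$ and $\mathsf Y$, so \eqref{T} and \eqref{dict} hold on it. By (G3) and $(*)$ it is $\cH(w,u)$. Parts (a), (b) and irreducibility follow as before, and the theorem is proved. \hfill$\square$

\paragraph{Speculation on the other 6d theories:}
Let $G$ be simply laced, with rank $r_G$, Coxeter number $h_G$ and dimension $d_G=r_G(h_G+1)$. Let $K$ be the fixed subgroup of the Chevalley involution. For $G=A_{N-1},D_l,E_6,E_7,E_8$, its Lie algebra is $\so(N)$, $\so(l)^2$, $\mathfrak{sp}(8)$, $\mathfrak{sl}(8)$, $\so(16)$ respectively. In each case $\dim K=r_Gh_G/2$, and the Killing form of $K$ is $h_G-2$ times the basic form of $G$. Measuring levels by the latter form, we get
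\[
c(\hat K_\ell)=\frac{r_Gh_G\,\ell}{2\ell+h_G-2}\ .
\]
For $k=2-n-h_G$ this gives $c(\hat K_k)+c(\hat K_n)=r_Gh_G$. The central charge from the anomaly of the 6d theory of type $G$ \cite{ABT} then splits as
\begin{equation}
(n+1)\,r_G+\frac{h_Gd_G}{n-2}=c\left(\frac{(\hat G_1)^n}{\hat K_n}\right)+c\left(\frac{\hat G_k}{\hat K_k}\right)\ .
\end{equation}
The theories $(\hat G_1)^n/\hat K_n$ and $\hat K_n$ have the central charges assigned in \cite{NT} to $\RCFT[D_n,G]$ and $\RCFT[G,D_n]$ respectively. We therefore expect $\hat G_k/\hat K_k$ to be the para-$W$ algebra of the dihedral orbifold for every $G$. Outside type $A$ this is a conjecture, supported here only by the central charge. We do not know a comparable coset when $\Gamma$ is of type $E$.

\end{document}
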